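\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\Qbar}{\overline{\mathbf Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title[Acyclic varieties of prime index]{
  Acyclic varieties of prime index and minimal dimension
}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

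\section{Introduction} \label{s.intro}

This paper concerns zero-cycles on varieties over the function field $K$
of a curve over an algebraically closed field of characteristic zero.
Call a smooth, projective, geometrically connected variety $Y$
{\em acyclic} if $H^i(Y,\cO_Y)=0$ for all $i>0$.
The {\em index} $\ind(Y)$ is the greatest common divisor of the degrees
of the closed points of $Y$.
We determine, for every $d$, the primes that can divide the index of an
acyclic variety of dimension $d$ over $K$.
In particular, we find an acyclic surface of index $3$.

Over any field, the Riemann--Roch theorem expresses $\chi(\cO_Y)$ through
Chern numbers, which are degrees of zero-cycles.
So the index of an acyclic variety of dimension $d$ divides the
denominator
\begin{equation}
\label{todd}
T_d=\prod_p p^{\lfloor d/(p-1)\rfloor}
\end{equation}
of the Todd polynomial \cite[Lemma 1.7.3]{Hir}.
Over the completions of $K$ the index is always $1$
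\cite[Thm.\ 1]{ELW}, and over $K$ itself there is no topological
obstruction to index $1$ \cite[Thm.\ 7.6]{CTV}.
Our main result says that, nevertheless, no prime can be removed from
(\ref{todd}) once $d\ge 2$.

\begin{thm}
\label{thm.main}
Let $K$ be the function field of a curve over an algebraically closed
field of characteristic zero, let $p$ be a prime, and let $d$ be a
positive integer.
Then the following are equivalent:
\begin{itemize}
\item[(i)] Some acyclic variety of dimension $d$ over $K$ has index
divisible by $p$.
\item[(ii)] Some acyclic variety of dimension $d$ over $K$ has index $p$.
\item[(iii)] $d\ge \max(2,p-1)$.
\end{itemize}
\end{thm}

Comparing with (\ref{todd}), we obtain the following.

\begin{cor}
\label{cor.todd}
For $d\ge 2$, let $c_d$ be the least common multiple of the indices of
the acyclic varieties of dimension $d$ over $K$.
Then $c_d$ divides $T_d$, the two numbers have the same prime factors,
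and every prime $p>1+d/2$ occurs in both to the same power.
\end{cor}

Section \ref{s.prelim} sets up an obstruction to zero-cycles of degree
prime to $p$, and Section \ref{s.proof} applies it to prove
Theorem \ref{thm.main}.
In Section \ref{s.example} we describe the surfaces of index $3$ and the
consequence for the integral Hodge conjecture.

Serre asked in 1958 whether an acyclic variety over $K$ always has a
rational point \cite[p.\ 152]{GS}.
This is true for rationally connected varieties, by Graber, Harris, and
Starr \cite{GHS}, and false for Enriques surfaces
\cite{GHMS,Lafon,Starr}.
Esnault raised the question of the index of such examples
(see \cite{Starr}), and Colliot-Th\'el\`ene and Voisin asked for an
acyclic surface of index greater than $1$ \cite[Question 7.9]{CTV}.
Ottem and Suzuki \cite{OS} answered this with Enriques surfaces of even
index.
Thus the equivalence of (i) and (iii) for $p=2$ is due to them.
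Their examples in higher dimension also concern only the prime $2$.

The plan of Section \ref{s.prelim} is taken from \cite{OS}.
A specialization gives a congruence between the degree of a closed point
and a sum of local invariants at half of the degenerate fibers, and
monodromy then forces these invariants to be equal.
The use of Hilbert's irreducibility theorem and of reduction modulo a
prime is also found there.
We specialize the base curve to a reducible curve, as in \cite{GHMS}, and
obtain a criterion for arbitrary families of $\mu_p$-torsors.
The main new point is a family which meets this criterion in the smallest
possible dimension.
Its members are twisted forms of quotients by $\mu_p$ of hypersurfaces
\begin{equation}
\label{hyper}
\sum_{i\in\Z/p}(f_is_0^p+g_is_1^p)\,x_i^p=0
\end{equation}
in $\bP^1\times\bP^{p-1}$.

These examples give only the first power of each prime.
We do not determine the exponent of $p$ in $c_d$ for $p\le 1+d/2$.
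For surfaces, where $T_2=12$, the indices $1$, $2$, and $3$ occur,
and we leave open whether $4$, $6$, and $12$ do.

\section{Preliminaries} \label{s.prelim}

Throughout, $p$ is a prime, $\zeta\in\Qbar$ is a primitive $p^{\rm th}$
root of unity, and $k_0=\Q(\zeta)$.
Discrete valuations have value group $\Z$.

\begin{lemma}
\label{l.basechange}
Let $Y$ be a projective variety over $\Qbar(t)$ whose index is divisible
by $p$, and let $K$ be as in Theorem \ref{thm.main}.
Then there is an embedding $\Qbar(t)\to K$ for which $p$ divides
$\ind(Y_K)$.
\end{lemma}

\begin{proof}
Let $k\supset\Qbar$ be the field of constants of $K$.
By Riemann--Roch we can choose $t\in K$ with $[K:k(t)]$ prime to $p$.
A zero-cycle of degree prime to $p$ on $Y_K$ pushes forward to such a
cycle on $Y_{k(t)}$, and the latter is defined over $k'(t)$, where $k'$ is
the function field of a smooth variety over $\Qbar$.
Specializing successively along a flag of smooth subvarieties through a
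closed point \cite[\S 20.3]{Fulton}, we get a zero-cycle of the same
degree on $Y$, a contradiction.
\end{proof}

Let $\A$ be an affine space over $k_0$, whose coordinates
$a_1,\ldots,a_N$ are assigned positive degrees $\nu_1,\ldots,\nu_N$.
We write
$$\lambda*a=(\lambda^{\nu_1}a_1,\ldots,\lambda^{\nu_N}a_N).$$
Let $\delta_1,\ldots,\delta_r$ be absolutely irreducible homogeneous
polynomials on $\A$, no two proportional, of degrees $d_1,\ldots,d_r$.
Put $\delta=\delta_1\cdots\delta_r$, and let $U\subset\A$ be the open set
where $\delta\ne 0$.

By a {\em twisted family} over $U$ we mean a projective morphism
$\pi\colon\cW\to U$, with an action of $\G_m$ on $\cW$, such that
$$\pi(\lambda x)=\lambda^p*\pi(x)$$
and such that $\mu_p\subset\G_m$ acts freely.
Then $\mu_p$ acts on the fiber $W_a$ over any field-valued point $a$ of
$U$, and we put $Y_a=W_a/\mu_p$.

Given a twisted family, we choose a point $b\in U(k_0)$ and a ring
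$R=\Z[\zeta,1/M]$, with $M$ divisible by $p$, over which all these data
extend.
That is, $b$ and the $\delta_i$ have coefficients in $R$, the element
$\delta(b)$ is a unit, and $\pi$ extends to a projective equivariant
morphism over $U_R=\{\delta\ne 0\}$ on whose source $\mu_p$ still acts
freely.
Any sufficiently divisible $M$ will do.

\begin{prop}
\label{p.norm}
Let $F$ be a field containing $k_0$, let $a\in U(F)$, and suppose $Y_a$
has a closed point of degree $m$.
Then there exists $G\in F^*$ with the following property.
\begin{itemize}
\item[$(*)$] If $v$ is a discrete valuation of $F$ whose ring $\cO_v$
contains $R$, and $h\in F^*$ satisfies $h*a\in U_R(\cO_v)$, then
$v(G)\equiv m\,v(h)\pmod p$.
\end{itemize}
If $\sigma$ is an automorphism of $F$ fixing $k_0$ and $a$, then
$\sigma(G)$ also satisfies $(*)$.
\end{prop}

\begin{proof}
Let $E$ be the residue field of the closed point, and let $\bar x$ be a
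point of $W_a(\overline E)$ above it.
The Galois group of $E$ moves $\bar x$ by a cocycle with values in
$\mu_p$.
By Hilbert's Theorem 90, there is $\lambda_0\in\overline E^*$ such that
$g=\lambda_0^p$ lies in $E$ and $x=\lambda_0\bar x$ is $E$-rational.
The point $x$ lies over $g*a$.
We take $G=N_{E/F}(g)$.

Let $v$ and $h$ be as in $(*)$, and let $w$ be a valuation of $E$ above
$v$.
We claim that $p$ divides $w(h/g)$.
If not, then $E'=E(\lambda)$, where $\lambda^p=h/g$, is a cyclic extension
of degree $p$, totally ramified at $w$.
Let $\gamma$ be its automorphism with $\gamma(\lambda)=\zeta\lambda$.
The point $x'=\lambda x\in\cW(E')$ satisfies $\gamma(x')=\zeta x'$.
It lies over $h*a\in U_R(\cO_v)$, so by properness it extends over the
valuation ring of $E'$.
As $\gamma$ acts trivially on the residue field, the reduction of $x'$ is
fixed by $\zeta$.
This contradicts freeness, and the claim follows.

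Writing $f_w$ for the residue degrees, we now have
$$v(G)=\sum_w f_w\,w(g)\equiv\sum_w f_w\,w(h)=m\,v(h)\pmod p.$$
For the last assertion, apply $(*)$ to $v\circ\sigma$ and
$\sigma^{-1}(h)$.
\end{proof}

Let $\cP$ denote the affine space of tuples $A=(A_1,\ldots,A_N)$, where
$A_j$ is a form of degree $\nu_j$ in $X_0,X_1,X_2$.
Then $\delta_i(A)$ is a form of degree $d_i$.
The next lemma is proved by the method of Harris \cite{Harris}.

\begin{lemma}
\label{l.monodromy}
Let $C\subset\bP^2$ be a smooth conic.
For $A$ in a dense open subset of $\cP$, the zeros of the forms
$\delta_i(A)$ on $C$ make up disjoint sets $J_i$ of $2d_i$ points each.
The geometric monodromy group of $J=\coprod J_i$ over this open subset is
the product of symmetric groups $\prod_i\Sym(J_i)$.
\end{lemma}

\begin{proof}
We work over $\C$.
The forms of degree $\nu_j$ cut out on $C\simeq\bP^1$ the complete linear
system of degree $2\nu_j\ge 2$.
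Hence, after trivializing $\cO(1)$ locally, we may prescribe $A$
arbitrarily on any subscheme of $C$ of length $3$.

Fix $i$, a point $P_0\in C$ with local parameter $\tau$, and a point
$a_0\in\{\delta_i=0\}$ at which $d\delta\ne 0$.
Let $\cP_0\subset\cP$ be the affine subspace given by
$A\equiv a_0\pmod{\tau^2}$.
The coefficient of $\tau^2$ is still arbitrary, so for general
$A\in\cP_0$ the form $\delta(A)$ vanishes to order exactly $2$ at $P_0$.
The value of $A$ at any other point is arbitrary as well.
So the zero scheme of $\delta(A)$ in
$\cP_0\times(C\smallsetminus P_0)$ is, locally, smooth over
$\{\delta=0\}$, and hence is reduced.
By generic smoothness, the remaining zeros of $\delta(A)$ are simple for
general $A\in\cP_0$.
Take such an $A$, and choose $A'\in\cP$ with
$d\delta_{a_0}(A'(P_0))\ne 0$.
Near $P_0$ the equation $\delta(A+\varepsilon A')=0$ can be solved as
$\varepsilon=c\tau^2+\cdots$, with $c\ne 0$.
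Thus all zeros are simple for small $\varepsilon\ne 0$, which proves the
first assertion.
Moreover, a loop around $\varepsilon=0$ exchanges two points of $J_i$ and
fixes the rest of $J$.

The triples $(A,P,P')$, where $P\ne P'$ are zeros of $\delta_i(A)$ on $C$,
form an irreducible variety.
Indeed, it is locally trivial over the space of pairs $(P,P')$, with fiber
the product of an affine space and two copies of $\{\delta_i=0\}$.
So the monodromy is doubly transitive on $J_i$, and the conjugates of the
transposition found above generate $\Sym(J_i)$.
\end{proof}

\begin{prop}
\label{p.obstruction}
Let $\cW\to U$ be a twisted family, and assume that $p$ divides each of
$d_1,\ldots,d_r$.
Then for any nonempty open $U'\subset U$ there exists
$a\in U'(k_0(t))$ such that every closed point of
$Y_a\otimes\Qbar(t)$ has degree divisible by $p$.
\end{prop}

\begin{proof}
Let $\ell$ be a prime not dividing $M$, and let $C$ be the conic
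$X_1X_2=\ell X_0^2$, with parameter $t=X_1/X_0$.
Consider tuples $A\in\cP(k_0)$ of the form
\begin{equation}
\label{choice}
A_j=b_jX_0^{\nu_j}+\ell B_j,
\end{equation}
where the $B_j$ have coefficients in $\Z[\zeta]$.
The substitution (\ref{choice}) is an automorphism of $\cP$, and integral
points are Zariski dense in every Hilbert set \cite[Ch.\ 9]{Lang}.
So, by Lemma \ref{l.monodromy} and Hilbert's irreducibility theorem, we
may choose $A$ such that $A(1,1,\ell)\in U'$, the zeros of $\delta(A)$ on
$C$ are simple, and $\Gal(\Qbar/k_0)$ acts on $J$ through the whole group
$\prod\Sym(J_i)$.
Put
$$a=A(1,t,\ell/t)\in U'(k_0(t)).$$

Suppose $Y_a\otimes\Qbar(t)$ has a closed point of degree $m$.
It is defined over $F=k_1(t)$, for some finite Galois extension $k_1$ of
$k_0$ over which the points of $J$ are rational.
Let $G\in F^*$ be given by Proposition \ref{p.norm}.

Let $O\supset R$ be the local ring of $k_1$ at a prime above $\ell$.
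The equation of $C$ defines a model in $\bP^2_O$, whose special fiber is a
pair of lines.
This model is regular except possibly at the node $(1:0:0)$ of the special
fiber.
Resolving that point, we obtain a regular model $\cC$.
Let $L\subset\cC$ be the proper transform of one of the two lines, and let
$H$ be the pullback to $\cC$ of the divisor $X_0=0$.
Then $H\cdot L=1$.

By (\ref{choice}), $\delta(A)$ does not vanish at the node.
So it does not vanish identically on any component of the special fiber of
$\cC$, and the divisor of $\delta_i(A)$ on $\cC$ is
$\sum_{P\in J_i}\overline P$, where $\overline P$ denotes the closure of
$P$.
Each $\overline P$ is a section, so $\overline P\cdot L$ is $0$ or $1$.
Let $J^+\subset J$ be the set on which it is $1$.
Since $\delta_i(A)$ has degree $d_i$ on $L$, the set $J^+$ contains
exactly $d_i$ of the $2d_i$ points of $J_i$.

Let $\Gamma$ be a prime divisor on $\cC$ other than the $\overline P$.
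Choose a coordinate $X_j$ which does not vanish identically on $\Gamma$,
and put $h=X_0/X_j$.
Then
$$h*a=A(X_0/X_j,\,X_1/X_j,\,X_2/X_j)$$
is a point of $U_R$ with values in the local ring of $\Gamma$, and
$\ord_\Gamma(h)$ is the multiplicity of $\Gamma$ in $H$.
So $(*)$ gives
$$\divisor(G)\equiv mH+\sum_{P\in J}e_P\overline P\pmod p,$$
where $e_P\in\Z/p$ is the multiplicity of $P$ in the restriction of
$\divisor(G)-mH$ to the generic fiber.
Intersecting with $L$, we find
$$m+\sum_{P\in J^+}e_P=0\quad\text{in }\Z/p.$$

The same holds for $\sigma(G)$, for every $\sigma\in\Gal(k_1/k_0)$, and
this replaces $e_P$ by $e_{\sigma^{-1}P}$.
Hence the equation holds with $J^+$ replaced by any subset of $J$ which
contains exactly half of each $J_i$.
Comparing two such subsets that differ in one point, we see that $e_P$
takes a single value $e_i$ on $J_i$.
Therefore $m=-\sum d_ie_i=0$ in $\Z/p$.
\end{proof}

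\section{Proof of the main theorem} \label{s.proof}

Clearly (ii) implies (i).
If (i) holds, then $p$ divides $T_d$, so $d\ge p-1$.
Also $d\ne 1$, since an acyclic curve is a conic, which has a $K$-point by
Tsen's theorem.
So (i) implies (iii).
Taking the product with a projective space changes neither acyclicity nor
the index, so it remains to find an acyclic variety of index $p$ and
dimension $\max(2,p-1)$.

Assume first that $p$ is odd.
Subscripts $i$ are taken in $\Z/p$.
Let $W$ be a smooth hypersurface of the form (\ref{hyper}), over an
algebraically closed field containing $k_0$, and let $\mu_p$ act on
$\bP^1\times\bP^{p-1}$ by
\begin{equation}
\label{action}
s_0\mapsto s_0,\qquad s_1\mapsto\zeta s_1,\qquad
x_i\mapsto\zeta^{-i}x_i.
\end{equation}
The fixed points are the $2p$ pairs of coordinate points.
So the action on any hypersurface (\ref{hyper}), smooth or not, is free
exactly when all $f_i$ and $g_i$ are nonzero.

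In that case $W/\mu_p$ is acyclic.
Indeed, $\cO(-p,-p)$ has cohomology only in degree $p$, so $W$ is connected
and $H^j(W,\cO_W)=0$ for $0<j<p-1$.
By adjunction, the residues of
$$\frac{s_0^{p-2-j}s_1^j\,(s_0\,ds_1-s_1\,ds_0)\wedge\Omega}
{\sum_i(f_is_0^p+g_is_1^p)x_i^p},\qquad 0\le j\le p-2,$$
are a basis of $H^0(W,\omega_W)$, where $\Omega$ is the contraction of
$dx_0\wedge\cdots\wedge dx_{p-1}$ with the Euler vector field.
Since $p$ is odd, $\Omega$ is invariant under (\ref{action}).
So these forms are multiplied by $\zeta^{j+1}\ne 1$, and
$H^{p-1}(W,\cO_W)$ has no nonzero invariants.

We now place these hypersurfaces in a twisted family.
For Proposition \ref{p.obstruction} to apply, the $p$ divisors $f_i=0$
should become a single irreducible divisor, and likewise the divisors
$g_i=0$.
We arrange this by twisting $\bP^{p-1}$ by a torsor under a group which
permutes the coordinate points.

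Give coordinates $v,y,z$ on $\A^3$ the degrees $1,1,p-1$.
The polynomial
$$u=v^p+yz$$
is absolutely irreducible and homogeneous of degree $p$.
Let $S\subset\A^3$ be the open set where $u\ne 0$.
Let $\cT$ be the scheme with coordinates $\theta,v,y_i,z_i$ defined by
$$\theta\ne 0,\qquad y_iz_i=\zeta^i\theta-v\quad(i\in\Z/p).$$
At each point of $\cT$, at most one of the products $y_iz_i$ is zero.
As $\prod_i(\zeta^i\theta-v)=\theta^p-v^p$, the formulas $y=\prod y_i$ and
$z=\prod z_i$ define a morphism $\cT\to S$, with $u=\theta^p$.

Let $T=\{(\tau_i)\in\G_m^p\mid\prod\tau_i=1\}$.
We let $\tau\in T$, and a generator $\sigma$ of $\Z/p$, act on $\cT$ by
\begin{align*}
\tau(\theta,v,y_i,z_i)&=(\theta,v,\tau_iy_i,\tau_i^{-1}z_i),\\
\sigma(\theta,v,y_i,z_i)&=(\zeta\theta,v,y_{i+1},z_{i+1}).
\end{align*}
This makes $\cT\to S$ a torsor under $Q=T\rtimes\Z/p$.
To see this, factor the morphism through the \'etale $\Z/p$-cover $S'$ of
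$S$ given by $\theta^p=u$.
The variety $S'$ is geometrically irreducible, and it is covered by the
open sets $S'_j$ on which $\zeta^i\theta-v\ne 0$ for all $i\ne j$.
Over $S'_j$ the $y_i$ with $i\ne j$ are arbitrary units, and they determine
the remaining coordinates.
So $\cT\to S'$ is a $T$-torsor.
In particular, $\cT$ is smooth and geometrically irreducible.

There is also an action of $\G_m$ on $\cT$, commuting with $Q$:
$$\lambda(\theta,v,y_i,z_i)=
(\lambda^p\theta,\lambda^pv,\lambda y_i,\lambda^{p-1}z_i).$$
It covers the map $a\mapsto\lambda^p*a$ of $S$.
The element $\zeta\in\G_m$ acts in the same way as
$(\zeta,\ldots,\zeta)\in T$.

We let $Q$ act on $\bP^{p-1}$ by $\sigma(x_i)=(x_{i+1})$ and
$\tau(x_i)=(\rho_ix_i)$, where $(\rho_i)$ is determined up to a scalar by
$\rho_{i+1}/\rho_i=\tau_i$.
Then $(\zeta,\ldots,\zeta)$ acts by $x_i\mapsto\zeta^ix_i$.

Next we define the coefficients in (\ref{hyper}).
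For $0\le e\le p-1$, put
$$M_{i,e}=\prod_{j=0}^{e-1}y_{i+j}^{\,e-j}
\prod_{j=e+1}^{p-1}z_{i+j}^{\,j-e}.$$
Because $\prod\tau_i=1$, an element $\tau\in T$ multiplies $M_{i,e}$ by
$$\varepsilon_i(\tau)=\prod_{j=0}^{p-1}\tau_{i+j}^{-j},$$
independently of $e$.
These characters satisfy
\begin{equation}
\label{chars}
\varepsilon_{i+1}(\tau)/\varepsilon_i(\tau)=\tau_i^{-p},
\qquad \prod_i\varepsilon_i=1.
\end{equation}
The weight of $M_{i,e}$ for $\G_m$ is congruent modulo $p$ to
$\sum_{j=0}^{p-1}(e-j)$, which is divisible by $p$ since $p$ is odd.
We write this weight as $p\kappa_e$.

Let $\A=\A^3\times\A^{2p^2}$, with additional coordinates $\alpha_{e,l}$
and $\beta_{e,l}$, for $0\le e,l\le p-1$.
We give these the degrees $D-l-\kappa_e$ and $D-1-l-\kappa_e$,
respectively, where $D$ is large enough to make all degrees positive.
An element $\lambda\in\G_m$ acts on $\A^{2p^2}$ by
$a\mapsto\lambda^p*a$, and $Q$ acts trivially.
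On $\cT\times\A^{2p^2}$, set
$$f_i=\sum_{e,l}\alpha_{e,l}(\zeta^i\theta)^lM_{i,e},\qquad
g_i=\sum_{e,l}\beta_{e,l}(\zeta^i\theta)^lM_{i,e}.$$
These functions have weights $pD$ and $p(D-1)$ for $\G_m$.
They transform under $T$ by $\varepsilon_i$, and
$f_i\circ\sigma=f_{i+1}$, $g_i\circ\sigma=g_{i+1}$.

At every geometric point of $\cT$, the linear map
$\alpha\mapsto(f_i)_{i\in\Z/p}$ is surjective, and the same holds for
$\beta\mapsto(g_i)$.
Indeed, fix $i$.
The monomial $M_{i,e}$ involves neither $y_{i+e}$ nor $z_{i+e}$, so it is
nonzero for a suitable $e$.
Take the $\alpha_{e,l}$ to be the coefficients of a polynomial of degree
$p-1$ with roots $\zeta^j\theta$, $j\ne i$, and take the other coordinates
of $\alpha$ to be zero.
Then $f_i\ne 0$, and $f_j=0$ for $j\ne i$.

It follows that the zero schemes of the $f_i$ are distinct vector bundles
over $\cT$.
They are geometrically integral, and $\sigma$ permutes them transitively.
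By (\ref{chars}), $\prod f_i$ is invariant under $Q$.
So it descends to a function on $S\times\A^{2p^2}$, homogeneous of degree
$pD$, with geometrically integral zero scheme.
Multiplying by a suitable integer power of $u$, we obtain an absolutely
irreducible homogeneous polynomial $\delta_2$, of degree divisible by $p$.
In the same way $\prod g_i$ gives $\delta_3$, and we put $\delta_1=u$.
No two of these are proportional, since only $\delta_2$ involves $\alpha$
and only $\delta_3$ involves $\beta$.
Let $U=\{\delta_1\delta_2\delta_3\ne 0\}$.

Equation (\ref{hyper}) now defines a hypersurface in
$\cT\times\A^{2p^2}\times\bP^1\times\bP^{p-1}$.
It is stable under $Q$, acting trivially on $\bP^1$, because
$\varepsilon_i(\tau)\rho_i^p$ is independent of $i$ by (\ref{chars}).
It is also stable under $\G_m$, acting on $\bP^1$ by
$(s_0:s_1)\mapsto(s_0:\lambda s_1)$ and trivially on $\bP^{p-1}$.
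The anticanonical bundle of $\bP^1\times\bP^{p-1}$ is $Q$-linearized, so
the hypersurface descends to a projective scheme over
$S\times\A^{2p^2}$.
Let $\cW\to U$ be the restriction of this scheme, with the induced action
of $\G_m$.

The geometric fibers of $\cW\to U$ are the hypersurfaces (\ref{hyper}) with
all coefficients nonzero.
Since $\zeta\in\G_m$ and $(\zeta,\ldots,\zeta)\in T$ act in the same way
on $\cT\times\A^{2p^2}$, the action of $\mu_p$ on the fibers is
(\ref{action}), which is free.
Thus $\cW\to U$ is a twisted family, and $p$ divides $d_1$, $d_2$, and
$d_3$.
The linear system (\ref{hyper}) has no base points, so by Bertini's theorem
the fibers are smooth over a nonempty open set $U'\subset U$.

By Proposition \ref{p.obstruction} and Lemma \ref{l.basechange}, there is
a point $a\in U'(K)$ such that $p$ divides the index of $Y_a$.
We have seen that $Y_a$ is acyclic, of dimension $p-1$.
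Its cover $W_a$ lies in the product of $\bP^1$ with a Brauer--Severi
variety, and the latter is $\bP^{p-1}_K$ by Tsen's theorem.
Intersecting $W_a$ with a line in a fiber over $\bP^1$ and pushing forward,
we get a zero-cycle of degree $p$ on $Y_a$.
So $\ind(Y_a)=p$.

For completeness, we recover Enriques surfaces of even index \cite{OS}
from Proposition \ref{p.obstruction}.
Let $p=2$, and write $(x:x')$ for coordinates on $\bP^3$, where $x$ and
$x'$ are pairs of variables.
Consider in $\bP^1\times\bP^3$ the equations
$$q(x)+q'(x')=0,\qquad
s_0^2\bigl(f(x)+f'(x')\bigr)+s_1^2\bigl(g(x)+g'(x')\bigr)=0,$$
where $q,q',f,f',g,g'$ are binary quadratic forms.
Their coefficients are the coordinates of $\A$, with degrees
$2,1,3,2,2,1$, respectively.
Let $\G_m$ act with weight $1$ on $s_1$ and $x'$, and with weight $0$ on
$s_0$ and $x$.
Then $\mu_2$ acts freely away from the zeros of the resultants of the pairs
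$(q,f)$, $(q,g)$, $(q',f')$, and $(q',g')$.
These four resultants are absolutely irreducible and have even degree.
The general fiber is a K3 surface, so we obtain an Enriques surface $Y_a$
of even index over $K$.
The bundles $\cO(1,0)$ and $\cO(0,1)$ descend to $Y_a$, where their
intersection number is $2$.
So $\ind(Y_a)=2$, and the proof is complete.

\section{Example} \label{s.example}

Take $p=3$.
Geometrically, $W$ is then a surface of bidegree $(3,3)$ in
$\bP^1\times\bP^2$.
It is simply connected, it is fibered in plane cubics over $\bP^1$, and
$\omega_W=\cO(1,0)$.
The quotient $W/\mu_3$ is a minimal surface of Kodaira dimension $1$, with
$p_g=q=0$ and fundamental group $\Z/3$.
The function $(s_1/s_0)^3$ defines an elliptic fibration on it, with triple
fibers over $0$ and $\infty$.
So our surfaces of index $3$ are Dolgachev surfaces of type $(3,3)$.

The index of these surfaces, and of their analogues for larger $p$, is not
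accounted for by the homology of a model.
The implication from (i) to the failure of the integral Hodge conjecture
in the next result is due to Colliot-Th\'el\`ene and Voisin
\cite[Thm.\ 7.6]{CTV}; we include the short argument.

\begin{thm}
\label{thm.example}
For every odd prime $p$ there is a smooth complex projective variety $X$ of
dimension $p$, defined over $\Qbar$, and a morphism
$\varphi\colon X\to\bP^1$ with acyclic general fiber, such that
{\em (i)} every curve in $X$ has degree over $\bP^1$ divisible by $p$, and
{\em (ii)} some integral Hodge class in $H_2(X,\Z)$ has degree $1$ over
$\bP^1$.
When $p=3$, the general fiber is a Dolgachev surface, and $CH_0(X)=\Z$.
\end{thm}

\begin{proof}
Let $X\to\bP^1$ be a smooth projective model of the variety $Y_a$ over
$\Qbar(t)$ constructed in Section \ref{s.proof}.
By the specialization argument of Lemma \ref{l.basechange}, the index over
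$\C(t)$ is still divisible by $p$.
This is (i).

The smooth fibers of $\varphi$ carry no holomorphic forms of positive
degree, so a holomorphic $2$-form on $X$ is zero.
For the same reason a holomorphic $1$-form on $X$ is the pullback of a
rational form on $\bP^1$.
That form can have no poles, so it is zero as well.
In particular, every class in $H_2(X,\Z)$ is a Hodge class, and every class
in $H^2(X,\Z)$ is the first Chern class of a line bundle.

Let $e$ be the index of the image of $H_2(X,\Z)$ in $H_2(\bP^1,\Z)$.
Modulo torsion, the class of a smooth fiber $\Phi$ equals $e\,c_1(L)$ for
some line bundle $L$.
As $c_1(L)^2$ vanishes in rational cohomology, $\chi(L^{\otimes j})$ is a
polynomial of degree at most $1$ in $j$.
Hence
$$1=\chi(\cO_\Phi)=\chi(\cO_X)-\chi(L^{\otimes -e})
=e\bigl(\chi(\cO_X)-\chi(L^{-1})\bigr).$$
So $e=1$, which is (ii).

Finally, let $p=3$.
The general fiber is a surface with $p_g=q=0$ which is not of general type,
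so its Chow group of zero-cycles is $\Z$ by the theorem of Bloch, Kas, and
Lieberman \cite{BKL}.
Intersecting fibers with a multisection, we see that the difference of any
two points on general fibers is torsion in $CH_0(X)$.
Such points generate $CH_0(X)$.
Since $X$ has trivial Albanese variety, $CH_0(X)$ is torsion free by
Roitman's theorem \cite{Roitman}, and therefore $CH_0(X)=\Z$.
\end{proof}

\end{document}
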